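# On the Collapse of Memory in the Hopfield Dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-temperature sequential dynamics of the Hopfield model with $\alpha N$ random binary patterns, started at one of the patterns. We prove that for $\alpha\ge0.17$ the dynamics abandons the pattern: after a bounded number of updates per neuron, more than one neuron in eight is wrong. We also prove that at no load can the overlap descend to a value near $0.77$ and stay there. Since the overlap remains above $0.967$ for $\alpha\le0.1379$, the capacity of the dynamics lies between $0.1379$ and $0.17$.

## 1. Introduction and Main Results

The best known prediction about the Hopfield model [12] is due to Amit, Gutfreund and Sompolinsky [2]. It has two parts: a stored pattern is retrieved with a small error when the load $\alpha$ is below $0.138$, and above this load the memory collapses abruptly. Simulations of the dynamics put the collapse near $0.14$ [16].

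Rigorous work has concentrated on the first part. Newman [15], Loukianova [14] and Talagrand [18] found energy barriers around the patterns for $\alpha\le0.056$, $0.071$ and $0.08$. Feng, Shcherbina and Tirozzi [9] reached $0.113$ for a more general barrier. Stojnic [17] studied both kinds of barrier by random duality. The equilibrium free energy was recently identified in [1].

Much less is known about the second part. The available bounds [9, 14] show that there are no fixed points very close to a pattern. Such bounds cannot be expected to locate the collapse, because Gardner's computation [10] indicates that many fixed points survive near the pattern well beyond $0.138$. One has to show that the dynamics does not stop at them, and this is what we do here.

Let $\xi^0,\dots,\xi^p$ be independent and uniform on $\{\pm1\}^N$, with $p/N\to\alpha>0$. Put
$$J_{ij}=\frac1N\sum_{\mu=0}^p\xi_i^\mu\xi_j^\mu\quad(i\ne j),\qquad J_{ii}=0,\qquad h(t)=J\sigma(t).$$
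Every neuron has an independent Poisson clock of rate one. When clock $i$ rings, $\sigma_i$ is replaced by the sign of $h_i$, with any rule for ties. We start from $\sigma(0)=\xi^0$ and follow the overlap
$$m(t)=N^{-1}\sum_i\xi^0_i\sigma_i(t).$$
Denote by $\varphi$ the standard Gaussian density and put $H(\tau)=\int_\tau^\infty\varphi$. Limits of probabilities are taken as $N\to\infty$.

**Theorem 1.** *For every $\alpha\ge0.17$ there is $T<\infty$ such that*
$$\mathbf P\{\min_{t\le T}m(t)<3/4\}\to1 .$$

**Theorem 2.** *Let $m_*=1-2H(1.2)=0.7698\ldots$. There is $\eta>0$ such that, for every $\alpha>0$ and all sufficiently large $T$,*
$$\mathbf P\{m(t)\ge m_*-\eta\ \text{on }[0,T]\ \text{ and }\ m(t)\le m_*+\eta\ \text{on }[T/2,T]\}\to0 .$$

For small loads, Theorem 2 rests on a complementary bound. Put
$$\Theta(\tau)=\frac{1-2H(\tau)}{\tau}-2\varphi(\tau),\qquad \alpha_{\rm AGS}=\max_{\tau>0}\Theta(\tau)^2=0.137905\ldots$$
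Since $(\tau^2\Theta')'=2\tau^2(2-\tau^2)\varphi$, the function $\Theta$ first increases and then decreases. Its maximum is at $\tau\approx2.137$. For $\alpha<\alpha_{\rm AGS}$ let $\tau_\alpha$ be the larger root of $\Theta(\tau)=\sqrt\alpha$. Then $m_\alpha=1-2H(\tau_\alpha)>0.967$ is the overlap predicted in [2].

**Theorem 3.** *If $\alpha<\alpha_{\rm AGS}$, then $\mathbf P\{\min_{t\le T}m(t)\ge m_\alpha-\varepsilon\}\to1$ for all $T,\varepsilon>0$.*

**Remark 1.** Define the capacity of the dynamics as the infimum of the loads for which the conclusion of Theorem 1 holds. It lies in $[\alpha_{\rm AGS},0.17]$. To our knowledge, no upper bound near the predicted value was known. We do not determine the capacity exactly, and all our statements take $N\to\infty$ at fixed $T$.

**Remark 2.** Suppose that $m(t)$ converges to a deterministic nonincreasing function of $t$, with limit $m_\infty(\alpha)$. Then $m_\infty$ exceeds $0.967$ below $\alpha_{\rm AGS}$, is at most $3/4$ from $0.17$ on, and omits an interval around $m_*$. So it is discontinuous in $\alpha$. We do not prove this supposition, and the theorems do not use it.

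The proofs compare the network with a single spin driven by Gaussian noise and by its own past. Such descriptions come from dynamical mean-field theory [11, 13]. For the Sherrington–Kirkpatrick model with block updates they were proved in [7]. We need one for single updates and binary patterns, together with two structural facts. First, the past acts on the spin with nonnegative coefficients. Second, the spin is at least as predictable from the past as its own contribution to the noise. Constraints of the latter kind appear in [4, 8]. Together these facts limit the hysteresis that can hold the network near the pattern.

Section 2 derives the theorems from Lemma 1 and Proposition 1. Section 3 proves these two statements.

## 2. Proof of Main Results

By a change of signs we may assume $\xi^0=\mathbf 1$. For vectors indexed by neurons or by patterns we write $\langle v,w\rangle=N^{-1}\sum v_iw_i$, and $\|\cdot\|$ is the corresponding norm. For random variables, $\|\cdot\|$ is the $L^2$ norm. Products of vectors are taken coordinatewise, and $y_\pm=\max(\pm y,0)$. The instability of the current state is measured by
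$$u(t)=\langle(\sigma(t)h(t))_-,\mathbf 1\rangle .$$

**Lemma 1.** *There is $C$, independent of $T$ and locally uniform in $\alpha$, such that $\mathbf P\{\int_0^Tu(t)\,dt\le C\}\to1$.*

Fix $T$ and an even $n$, and put $\Delta=T/n$. Let $\sigma^k,h^k,m_k,u_k$ be the values at time $k\Delta$. Let $B_k$ be the set of neurons whose clocks ring in $(k\Delta,(k+1)\Delta]$. With probability tending to one, all $|B_k|\le2\Delta N$ and the operator norm of $J$ is bounded. Then $m(t)$ and $u(t)$ vary by $O(\sqrt\Delta)$ on each step of the grid. Let $K$ be the first $k$ with $m_k<1/2$, or $K=n$ if there is none.

**Definition 1.** An *effective process of accuracy $\delta$* for the numbers $(m_k,u_k)$ is built from three ingredients:

- a centred Gaussian vector $(\zeta^0,\dots,\zeta^K)$;
- independent Bernoulli variables $\iota=(\iota_k)$ of mean $1-e^{-\Delta}$, independent of $\zeta$;
- numbers $\Lambda_{kj}\ge0$ for $j<k\le K$.

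The spins are defined by $s^0=1$ and
$$\tilde h^k=m_k+\zeta^k+\alpha\sum_{j<k}\Lambda_{kj}s^j,\qquad s^{k+1}=\begin{cases}\operatorname{sign}\tilde h^k,&\iota_k=1,\\ s^k,&\iota_k=0.\end{cases}\tag{2.1}$$
Let $\Pi$ be the orthogonal projection onto the linear span of the $\zeta^j$. Put $\nu_k=\|\zeta^k\|$ and $\omega^k=\zeta^k-\Pi s^k$. We require, for $k\le K$:

- **(E1)** $|\mathbf Es^k-m_k|\le\delta$ and $|\mathbf E(s^k\tilde h^k)_--u_k|\le\delta$.
- **(E2)** $\big|\|\omega^k\|^2-\alpha\big|\le\delta$, $\ |\mathbf E\omega^k\zeta^0-\alpha m_k|\le\delta$, and $\nu_k^2\ge\alpha+1-m_k^2-\delta$.
- **(E3)** $|\alpha\sum_{j<k}\Lambda_{kj}m_j-\mathbf Es^k\zeta^0|\le\delta$.
- **(E4)** $\alpha\,\mathbf E\operatorname{Var}(s^k\mid\iota,\zeta^0,\dots,\zeta^{j-1})\le\operatorname{Var}(\omega^k\mid\zeta^0,\dots,\zeta^j)+\delta$ for $1\le j\le k$.

**Proposition 1.** *Fix $\alpha,T,\delta>0$. The probability that the numbers $(m_k,u_k)$ of the Hopfield dynamics admit an effective process of accuracy $\delta$ tends to one when first $N\to\infty$ and then $n\to\infty$.*

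Among events of given probability, a half-line maximizes the correlation with a standard Gaussian variable. Therefore, for a spin $s$ and $\tau\ge0$,
$$\mathbf P\{s=-1\}\le H(\tau)\quad\Longrightarrow\quad\|\Pi s\|\le2\varphi(\tau).\tag{2.2}$$

*Proof of Theorem 1.* We begin with a general level $\mu\in(1/2,1)$. Suppose that, for arbitrarily large $T$, the probability that $m(t)\ge\mu$ on $[0,T]$ does not tend to zero. Lemma 1 and Proposition 1 then give a sequence of effective processes with $\delta\to0$. Each has $m_j\ge\mu$ for all $j$, and has an index $k\ge n/2$ such that $u_k\to0$ along the sequence.

We work at this index and drop it from the notation. We pass to a subsequence along which all the numbers below converge, and omit terms tending to zero. Define $\tau$ by $m=1-2H(\tau)$, write $\varphi=\varphi(\tau)$, and put
$$a=\sqrt\alpha,\quad q=\sqrt{1-m^2},\quad \nu_0=a+2\varphi,\quad z=\zeta/\nu,\quad \Gamma=\alpha\sum_{j<k}\Lambda_{kj},\quad\gamma=\Gamma/\nu .$$
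By (E2), (E3) and (2.2),
$$\sqrt{\alpha+q^2}\le\nu\le\nu_0,\qquad \mu\Gamma\le\mathbf Es\zeta^0\le2a\varphi.\tag{2.3}$$

Since $\Lambda\ge0$, the memory term in (2.1) has modulus at most $\Gamma$. Since $\mathbf E(s\tilde h)_-\to0$, the spin is determined by $z$ outside the window
$$W=\{-\tau_e\le z\le-\tau_e+2\gamma\},\qquad \tau_e=(m+\Gamma)/\nu .$$
That is,
$$s=\operatorname{sign}(z+\tau_e)-2\cdot 1_A\quad\text{for an event }A\subset W.\tag{2.4}$$
In particular $\tau\le\tau_e<\infty$. Put $d=\tau_e-\tau$, $w=\mathbf P(W)$ and $D=\mathbf P(A)$. Then $D=H(\tau)-H(\tau_e)\le\varphi d$.

By (E2) we can write
$$z=\cos\theta\,\frac\omega a+\sin\theta\,e,\qquad \frac{\zeta^0}a=m\,\frac\omega a+q\,e_0,\tag{2.5}$$
where $e,e_0$ are standard Gaussian variables orthogonal to $\omega$. Let $\psi$ be the angle between them, with $\theta,\psi\in[0,\pi]$.

The variable $\Pi s=\nu z-\omega$ has component $\rho_1=\nu-a\cos\theta$ along $z$. Its part orthogonal to $z$ has norm $\rho_2=a\sin\theta$. Put $X=\rho_2\cos\psi$ and $Y=\rho_2\sin\psi$. From $\|\Pi s\|^2\le q^2\le\nu^2-\alpha$ we get $\cos\theta>0$. Computing $\mathbf Es\zeta^0$ from (2.5) improves (2.3) to
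$$\mu\Gamma\le m(a\nu\cos\theta-\alpha)+q\nu X.\tag{2.6}$$

Next we claim that
$$0\le2\varphi-\rho_1\le4\gamma D,\qquad\rho_2^2\le4wD,\qquad\rho_2\le3.2D+0.0465\,w.\tag{2.7}$$
Indeed, (2.4) gives $\rho_1\ge2\varphi(\tau_e)+2(\tau_e-2\gamma)D$, while $2\varphi-2\varphi(\tau_e)\le2\tau_eD$. Together with (2.2), this proves the first bound. Also $\rho_2=2\mathbf E\,1_Az'$ for a standard Gaussian $z'$ independent of $z$. The second bound follows from the Cauchy–Schwarz inequality. The third follows from $1_Az'\le1.6\cdot1_A+1_W(z'-1.6)_+$ and $\mathbf E(z'-1.6)_+<0.02325$.

Substitute (2.6) into the definition of $\tau_e$. Use $\nu_0-\nu=(2\varphi-\rho_1)+a(1-\cos\theta)$, the inequality $a(1-\cos\theta)\le\rho_2^2/a$, and (2.7). We obtain the main inequality
$$(1-S)\,d\le\tau_0-\tau+\frac q\mu X,\tag{2.8}$$
where
$$\tau_0=\frac{m(1+2a\varphi/\mu)}{a+2\varphi},\qquad\kappa=\frac{m(1-\alpha/\mu)}{\nu\nu_0},\qquad S=4\varphi\Big(\kappa_+\gamma+\Big(\kappa-\frac m\mu\Big)_+\frac wa\Big).$$
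Note that $\tau_0$ decreases in $a$ when $4\varphi^2<\mu$.

Now take $\mu=3/4$ and $\alpha\ge0.17$, so that $\tau\ge1.15$. Put $R=4\varphi^2/q^2$. This function of $\tau$ decreases for $\tau>1$, because $\varphi/H\le\tau+1/\tau$. We have
$$w\le0.8\gamma,\qquad\gamma\le\frac{2a\varphi}{\mu\nu},\qquad\kappa\le\frac{0.774\,m}{\nu^2},\qquad \frac a{\nu^3}\le\frac{0.385}{q^2}.$$
Hence $4\varphi\kappa_+\gamma\le0.8\,mR$. If $\kappa>0$, then also $m/(\mu\kappa)\ge(0.17+q^2)/0.58$. It follows that
$$S\le0.8\,mR\,\max(1,\;2.38-3.36q^2).$$
By monotonicity the following bounds hold, and each row gives $S\le0.4$.

| range of $\tau$ | $R\le$ | $m\le$ | $q^2\ge$ |
|---|---|---|---|
| $[1.15,1.45]$ | 0.388 | 0.853 | 0.272 |
| $[1.45,1.75]$ | 0.286 | 0.92 | 0.153 |
| $[1.75,\infty)$ | 0.194 | 1 | 0 |

Moreover $2\varphi q/\mu\le0.364$ and $w\le1.6\varphi/\mu$. So (2.7) gives $q\rho_2/\mu\le0.583\,d+0.019$, and (2.8) forces $\tau-\tau_0\le0.019$.

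To reach a contradiction it suffices to show that, with $a=0.4123$,
$$f(\tau)=(\tau-0.02)(a+2\varphi)-m(1+2a\varphi/\mu)>0\qquad(\tau\ge1.15).$$
We have $f'=a-2\varphi Q$, where $Q=\tau^2-0.02\tau+(a/\mu)(2\varphi-m\tau)$. On this range $Q\le\tau^2$ and $Q'>0$. Thus $f''\le2\varphi\tau^3<1$, and $f'\ge a-2\varphi\tau^2>0$ for $\tau\ge2.1$. The values of $f$ on a grid are as follows.

| $\tau$ | 1.15 | 1.2 | 1.3 | 1.4 | 1.5 | 1.6 | 1.7 | 1.8 | 1.9 | 2.0 | 2.1 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $10^3f$ | 11.7 | 10.6 | 8.1 | 5.7 | 3.8 | 3.0 | 3.6 | 6.3 | 11.3 | 19.0 | 29.7 |

Between grid points, $f$ lies at most $1/800$ below its linear interpolation. So $f>0$, and Theorem 1 is proved. $\square$

*Proof of Theorem 2.* We take $\eta<0.01$. Theorems 1 and 3 cover all loads outside $[\alpha_{\rm AGS},0.17]$; the proof of Theorem 3 does not use the present one. Suppose that no $\eta$ works on this interval. Letting $\eta\to0$ and arguing as above, we get (2.3)–(2.8) with
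$$\mu=m=m_*,\qquad\tau=1.2,\qquad0.3713\le a\le0.4124 .$$
For these values,
$$\varphi\le0.1942,\quad q/m\le0.83,\quad m/q\le1.21,\quad\kappa\le1.13,\quad\tau_0-\tau\le0.0033 .$$
Also $w\le H(1.2-2\gamma)-H(1.2)$.

By (2.3), $\gamma\le0.274$. Hence $w\le0.143$ and $S\le0.28$. Then (2.8) gives $d\le0.0046+1.153X_+$, and (2.7) gives $\rho_2\le0.034$.

We now repeat this step. By (2.6), $\gamma\le2a\varphi/\nu_0+0.83\rho_2\le0.229$. Hence $w\le0.114$, $S\le0.233$, and
$$d\le0.0044+1.083X_+,\qquad\rho_2\le0.0081+0.674X_+.\tag{2.9}$$
In particular $\rho_2\le0.025$, $\tau_e\le1.232$ and $\cos\theta\ge0.997$.

So $s$ is close to $\operatorname{sign}(z+\tau_e)$. We show that such a spin is too unpredictable to satisfy (E4).

Let $P_j$ be the projection onto the orthogonal complement of $\zeta^0,\dots,\zeta^j$. The ratio $\|P_j\omega\|/a$ equals $q>0.21$ for $j=0$ and vanishes for $j=k$. Choose $j\ge1$ with
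$$\|P_j\omega\|\le0.21a<\|P_{j-1}\omega\| ,$$
and let $\mathcal F$ be generated by $\iota,\zeta^0,\dots,\zeta^{j-1}$. By (E4),
$$\mathbf E\operatorname{Var}(s\mid\mathcal F)\le0.0441.\tag{2.10}$$

By (2.5), $P_{j-1}e_0=-(m/q)P_{j-1}\omega/a$. Decomposing $e$ along $e_0$ and its complement, we get
$$\|P_{j-1}z\|\ge0.21\Big(\cos\theta-\frac{mX_+}{qa}\Big)-\frac Ya\ge r,\qquad r:=0.2093-0.685X_+-2.694Y .$$
Here $0<r<0.21$. Two conditionally independent copies of $z$ given $\mathcal F$ have correlation at most $1-r^2$. Differentiating in the correlation gives
$$\mathbf E\operatorname{Var}(\operatorname{sign}(z+\tau_e)\mid\mathcal F)\ge\frac2\pi\int_{1-r^2}^1\frac{e^{-\tau_e^2/(1+y)}}{\sqrt{1-y^2}}\,dy\ge\frac{2\sqrt2}\pi e^{-\tau_e^2/(2-r^2)}\,r\ge0.41\,r .$$

Changing a spin on an event of probability $D$ changes its mean conditional variance by at most $4D$. So (2.4) and (2.10) give $0.41r\le0.0441+4\varphi d$. With (2.9), this yields
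$$0.038\le1.13X_++1.11Y .$$
On the other hand, $3.826^2+1.11^2<16$ and $X_+^2+Y^2\le\rho_2^2$. Therefore
$$1.13X_++1.11Y\le4(\rho_2-0.674X_+)\le0.0324 .$$
This contradiction proves Theorem 2. $\square$

*Proof of Theorem 3.* Take $\tau$ slightly below $\tau_\alpha$, so that
$$1-2H(\tau)>\tau(\sqrt\alpha+2\varphi(\tau)).\tag{2.11}$$
Consider an effective process with small $\delta$. We prove by induction on $k\le K$ that $\mathbf P\{s^k=-1\}\le H(\tau)$. By (E1), (E2), (2.2) and (2.11), this bound at index $j$ implies $m_j\ge\tau\nu_j>0$.

Assume the bound for all $j<k$, and condition on $\iota$. If there is no update before $k$, then $s^k=1$. Otherwise, delete from the memory sums in (2.1) the spins preceding the first update, which all equal $1$. Since $\Lambda\ge0$, we get
$$s^k\ge F(m_0+\zeta^0,\dots,m_{k-1}+\zeta^{k-1}),$$
where $F$ takes the values $\pm1$ and is nondecreasing in each argument. It is odd outside finitely many hyperplanes on which one argument is constant. Hence $\mathbf P\{F(\zeta)=-1\}=1/2$.

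Represent $\zeta$ as a linear function of a standard Gaussian vector. Each $\zeta^j$ is $\nu_j$-Lipschitz and $m_j\ge\tau\nu_j$. So the $\tau$-neighbourhood of $\{F(m+\zeta)=-1\}$ is contained in $\{F(\zeta)=-1\}$. By the Gaussian isoperimetric inequality [5], a set whose $\tau$-neighbourhood has measure at most $1/2$ has measure at most $H(\tau)$. This completes the induction.

Thus $m_k\ge1-2H(\tau)-\delta$ for all $k\le K$, and so $K=n$. Proposition 1 finishes the proof. $\square$

## 3. Auxiliary Results

Let $A$ be the $p\times N$ matrix with entries $\xi^\mu_i/\sqrt N$, $\mu\ge1$. Then
$$h^k=m_k+A^TA\sigma^k-\tfrac{p+1}N\sigma^k .$$
We use the following standard bound [19, Theorem 4.4.5]. An $r\times s$ matrix of independent uniform signs, or of standard Gaussians, has norm at most $C(\sqrt r+\sqrt s+y)$ with probability at least $1-2e^{-y^2}$. In particular we may assume that $A$ and $J$ have bounded norms.

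*Proof of Lemma 1.* The quantity $\langle\sigma(t),h(t)\rangle$ is bounded. It increases by $4|h_i|/N$ when neuron $i$ flips. Its compensator is $4\int_0^tu$, and the martingale part has variance $O(T/N)$. $\square$

We turn to Proposition 1. Call a sequence $\sigma=(\sigma^0,\dots,\sigma^n)$ *admissible* if $\sigma^0=\mathbf 1$ and $\sigma^{k+1}=\sigma^k$ outside $B_k$. For arbitrary fields $h=(h^k)$ put
$$V(\sigma,h)=\sum_{k<n}\langle1_{B_k},(\sigma^{k+1}h^k)_-\rangle+\max_k\,(1-\langle\sigma^k,h^k\rangle)_+ .$$
Call $(\sigma,h)$ *$\delta$-bad* if its numbers $(m_k,u_k)$ admit no effective process of accuracy $\delta$.

For the true dynamics the last term of $V$ tends to zero in probability, because $\langle\sigma,h\rangle$ is nondecreasing and starts at $1+o(1)$. The first term is at most $N^{-1}$ times the sum of $|h_i(t)-h_i^k|$ over all rings, where a ring of clock $i$ at time $t$ belongs to step $k$. Given the patterns, this bound has mean at most $\int_0^T\mathbf E\|h(t)-h^k\|\,dt\le CT\sqrt\Delta$. Hence
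$$\lim_{n\to\infty}\limsup_{N\to\infty}\mathbf P\{V>\vartheta\}=0\qquad\text{for all }\vartheta>0.\tag{3.1}$$

The *class* of neuron $i$ is the vector $(1_{B_k}(i))_{k<n}$. From now on we fix the clocks. We may assume that the class frequencies converge to the law of $\iota$, and that $\sum_k|B_k|\le2TN$.

We first treat Gaussian patterns. A few binary patterns may have large overlaps with the state and cannot be replaced by Gaussian ones. We keep them as an external field; a similar separation is used in [1].

Put $L(y)=y\sqrt{\log(e/y)}$. Let $b^k\in\mathbb R^N$ be deterministic vectors with entries in a fixed finite set, and let $\beta_k\ge0$. Call $(b,\beta)$ *$\eta$-regular* if, for all $k$ and with a fixed absolute constant $C_0$,
$$\sum_{\text{classes }I}|\langle b^k,1_I\rangle|\le\eta,\qquad\|b^k1_{B_k}\|\le C_0\sqrt\Delta\,\beta_k+\eta,\tag{3.2}$$
$$\langle|b^k|,1_I\rangle\le C_0\beta_kL(|I|/N)+\eta\quad\text{for every set }I\text{ of neurons}.\tag{3.3}$$

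**Lemma 2.** *Given $\alpha,T,\delta$, there is $\vartheta>0$ such that for every large $n$ there are $\eta,c_0>0$ with the following property. Let $(b,\beta)$ be $\eta$-regular. Let $G$ be a $p'\times N$ matrix of independent $\mathcal N(0,1/N)$ entries, with $|p'/N-\alpha|\le\eta$. Put*
$$h^k=m_k+b^k+G^TG\sigma^k-\alpha\sigma^k .$$
*For large $N$, with probability at least $1-e^{-c_0N}$, no admissible $\sigma$ such that $V\le\vartheta$ and $\langle b^k,\sigma^k\rangle\ge\beta_k^2-\eta$ for all $k$ is $\delta$-bad.*

*Proof.* The constants $c,C$ below depend only on $\alpha$ and $T$, and not on $n$. We take $\varepsilon$ small, then $\varepsilon_1$ with $\varepsilon_1\log(1/\varepsilon_1)$ much smaller than $\varepsilon^4$. We put $\eta=\varepsilon^2\Delta$.

*Step 1. The update rule is rarely violated.* A *pair* means $(k,i)$ with $i\in B_k$. Choose $M$, independent of $n$, such that neurons lying in more than $M$ sets $B_k$ account for fewer than $\varepsilon_1N/4$ pairs. Suppose that at least $\varepsilon_1N/2$ pairs satisfy $|h_i^k|\le\theta$. Then we can select such pairs $(k_i,i)$ for distinct $i$ in a set $I$ of size $\lceil\varepsilon_1N/(4M)\rceil$.

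Fix $\sigma$ and the selected pairs. Let $U$ be the set of neurons that never ring, so that $|U|\ge cN$. Condition on the columns of $G$ outside $U$. Then $(h_i^{k_i})_{i\in I}$ is a fixed vector plus $G_I^TG1_U$. It is Gaussian with covariance $(|U|/N)G_I^TG_I$.

The determinant of $G_I^TG_I$ is a product of independent variables $\chi^2_{p'-l}/N$, $0\le l<|I|$. So $\mathbf E\det(G_I^TG_I)^{-1/2}\le C^{|I|}$, and all selected fields have modulus at most $\theta$ with probability at most $(C\theta)^{|I|}$. There are at most $4^{2TN}$ choices of $\sigma$ and of the selection. For small $\theta$, independent of $n$, the total probability is at most $e^{-N}$.

Put $\vartheta=\min(\varepsilon,\varepsilon_1\theta/2)$. Outside this event, $V\le\vartheta$ implies that the set $\mathcal D$ of pairs with $\sigma_i^{k+1}\ne\operatorname{sign}h_i^k$ has at most $\varepsilon_1N$ elements.

*Step 2. Gaussian representation.* For a fixed $\mathcal D$, the trajectory is determined recursively by $G$. Put $y^k=G\sigma^k$. Let $E_k$ be the span of $\sigma^0,\dots,\sigma^k$ and $F_k$ the span of $y^0,\dots,y^k$. Let $e_k,f_k$ be the corresponding Gram–Schmidt vectors, equal to zero when no new direction appears.

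We use the conditioning method of [3, 4]. Reveal $Ge_0,G^Tf_0,Ge_1,G^Tf_1,\dots$ in this order. Each query is determined by the earlier answers. Given these answers, the projection of $Ge_k$ on $F_{k-1}^\perp$ is standard Gaussian on that subspace. The same holds for the projection of $G^Tf_k$ on $E_k^\perp$.

Complete these projections to standard Gaussian vectors $z'_k\in\mathbb R^{p'}$ and $z_k\in\mathbb R^N$ by adding auxiliary Gaussian coordinates in the missing directions. For a zero query use an auxiliary Gaussian vector. All the $z_k,z_k'$ are then independent.

We use the same auxiliary variables for every $\mathcal D$. They are independent of $G$. At the cost of a factor $2$ in probability, we may assume that the added coordinates are bounded by a constant depending on $n$. For nonzero queries this gives
$$\langle z'_k,f_j\rangle=o(1)\quad(j<k),\qquad\langle z_k,e_j\rangle=o(1)\quad(j\le k).\tag{3.4}$$
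Define $Z'v=\sum_j\langle v,e_j\rangle z'_j$ and $Zy=\sum_j\langle y,f_j\rangle z_j$. For $j<k$ we have $\langle Ge_k,f_j\rangle=\langle e_k,z_j\rangle f$-component by component; precisely, $\langle Ge_k,f_j\rangle f_j=\langle e_k,z_j\rangle f_j$. Likewise $\langle G^Tf_k,e_j\rangle e_j=\langle f_k,z'_j\rangle e_j$ for $j\le k$. Consequently, with errors $o(1)$ in norm,
$$y^k=Z'\sigma^k+Z^T\sigma^k+o(1),\qquad G^Ty^k=Zy^k+P_{E_k}Z'^Ty^k+o(1).\tag{3.5}$$

The *label* of $i$ consists of its class and the values $b_i^k$. Put $z(i)=(z_0(i),\dots,z_n(i))$. Consider couplings in which $i$ is uniform and $g$ is a standard Gaussian vector in $\mathbb R^{n+1}$, independent of the label of $i$. The minimum of $(\mathbf E|z(i)-g|^2)^{1/2}$ over such couplings is an $N^{-1/2}$-Lipschitz function of $z$. Its mean tends to zero, since the number of labels is bounded.

By Gaussian concentration, outside an event of probability $e^{-c\varepsilon^4N}$ there is a coupling with
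$$\mathbf E|z(i)-g|^2\le\varepsilon^4,\qquad\text{and}\qquad\|Z'^TZ'-\alpha\|_{E_n\to E_n}\le\varepsilon.\tag{3.6}$$
There are at most $\exp(\varepsilon_1N\log(2eT/\varepsilon_1))$ sets $\mathcal D$. So (3.6) holds for all of them at once, outside an event of exponentially small probability.

The rest of the argument is deterministic. We regard vectors in $\mathbb R^N$ as random variables on the coupling space.

By (3.4) and (3.6), for $v\in E_n$,
$$\operatorname{dist}(Z'v,F_j)\ge\sqrt\alpha\,\operatorname{dist}(v,E_j)-C\varepsilon\|v\|.\tag{3.7}$$
To see this, let $v'$ be the part of $v$ orthogonal to $E_j$. Take the scalar product of $Z'v$ with $Z'v'$, which is orthogonal to $F_j$ up to $o(\|v'\|)$.

*Step 3. Construction of the process.* Put $\iota_k=1_{B_k}(i)$ and $\zeta^k=\sum_j\langle y^k,f_j\rangle g_j$. For a random variable $\chi$ put $\mathcal W\chi=\sum_j\mathbf E[\chi g_j]f_j$. Under the isometry $y^k\leftrightarrow\zeta^k$, the vector $\mathcal Ws^k$ will correspond to $\Pi s^k$.

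We define $s^k$ and $\Lambda$ recursively. Suppose that the rows of $\Lambda$ with index below $k$ are nonnegative, and that $\nu_j>0$ for $j<k$. Then (2.1) defines $s^k$ as a nondecreasing function of $\zeta^0,\dots,\zeta^{k-1}$, whose discontinuities have probability zero. Smooth this function and integrate by parts. Since a finitely generated cone is closed, we obtain
$$\mathcal Ws^k=\sum_{j<k}\mathcal R_{kj}y^j,\qquad\mathcal R_{kj}\ge0 .$$
Define the next row by $\Lambda=(I-\mathcal R)^{-1}=\sum_{l\ge0}\mathcal R^l$. Its entries are nonnegative, and $\Lambda_{kk}=1$. Put $v^k=\sum_{j\le k}\Lambda_{kj}\sigma^j$ and $\bar\Lambda_k=\sum_{j\le k}\Lambda_{kj}$.

Call a point of the coupling space *exceptional* in any of three cases:

- $i$ occurs in $\mathcal D$;
- $|z(i)-g|>\varepsilon$;
- an error in the second relation of (3.5) exceeds $\varepsilon$ at $i$.

Put
$$\delta_k=\varepsilon+\mathbf P\{\text{exceptional, or }\sigma^j\ne s^j\text{ for some }j\le k\}.$$
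Then $\delta_0\le4\varepsilon$. Assume for now that $k\le K$ and that $\delta_k$ is below a small constant. Write $L_k=L(\delta_k)$.

By the argument for (2.2), $\|\mathcal W(\sigma^k-s^k)\|\le CL_k$. So (3.5) and (3.6) give
$$y^k=Z'\sigma^k+\mathcal Ws^k+O(L_k).\tag{3.8}$$
Applying $\Lambda$, we get $y^k=Z'v^k+O(\bar\Lambda_kL_k)$. For large $n$ all $m_j$ with $j\le K$ are at least $1/4$, so $\|v^k\|\ge\langle v^k,\mathbf 1\rangle\ge\bar\Lambda_k/4$. Also $\|y^k\|\le C$ by (3.5) and (3.6). It follows that
$$\bar\Lambda_k\le C,\qquad c\le\nu_k\le C,\qquad y^k=Z'v^k+O(L_k).\tag{3.9}$$
Substituting in (3.5), at nonexceptional points we have
$$h^k=m_k+\zeta^k+\alpha\sum_{j<k}\Lambda_{kj}\sigma^j+r^k+b^k+O(\varepsilon),\tag{3.10}$$
where $r^k\in E_k$ and $\|r^k\|\le CL_k$.

The external field is small as well. Since $g$ is independent of the label, (3.2) gives $|\mathbf Eb^ks^k|\le\eta$. By (3.3),
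$$\beta_k^2\le\mathbf Eb^k\sigma^k+\eta\le C\beta_kL_k+C\eta,\qquad\text{so}\qquad\beta_k\le CL_k.\tag{3.11}$$

*Step 4. Growth of the error.* We first show that the noise keeps renewing itself. Fix $l<k$, and consider the sets
$$I_0=\{\sigma^0=\dots=\sigma^k=1\},\qquad I_1=\{\sigma^0=\dots=\sigma^l=1,\ \sigma^k=-1\}.$$
The first contains $U$, so it has probability at least $c$. For the second, consider a spin $s$ updated exactly once before $k$, at a step $j\ge l$. By (3.9) it flips with probability at least $c$. Hence $\mathbf P(I_1)\ge c(k-l)\Delta-\delta_k$.

Every element of $E_l$ is constant on $I_0\cup I_1$. But $v^k=\bar\Lambda_k$ on $I_0$, and $v^k\le\bar\Lambda_k-2$ on $I_1$. So $\operatorname{dist}(v^k,E_l)^2\ge c(k-l)\Delta-\delta_k$. Using (3.7), (3.9) and $L_k^2\le\delta_k$, we get
$$\operatorname{dist}(y^k,F_l)^2\ge c(k-l)\Delta\qquad\text{if }(k-l)\Delta>C_1\delta_k,\tag{3.12}$$
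for a suitable constant $C_1$.

Now let $l$ be the last step before $k$ with $\iota_l=1$. Given the label and $g_0,\dots,g_l$, the spins $s^0,\dots,s^k$ are fixed, and $\zeta^k$ is Gaussian with standard deviation $\Sigma=\operatorname{dist}(y^k,F_l)$. If there is no such step, condition on the label only and put $\Sigma=\nu_k$.

Let $\mathcal N$ be the event that there is no such step or that $(k-l)\Delta>C_1\delta_k$. Each value of $l$ has probability at most $\Delta+o(1)$. Thus (3.12) gives
$$\mathbf P(\mathcal N^c)\le C\delta_k,\qquad\mathbf E[\Sigma^{-2}1_{\mathcal N}]\le C\log(e/\delta_k).\tag{3.13}$$

The variable $r^k$ is a linear function of $\sigma^0,\dots,\sigma^k$. Let $\tilde r^k$ be the same function of $s^0,\dots,s^k$. The two agree outside an event of probability $\delta_k$. By (3.10), a first disagreement at step $k+1$ requires $\iota_k=1$ and $|\tilde h^k|\le|\tilde r^k|+|b^k|+C\varepsilon$. Therefore
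$$\delta_{k+1}-\delta_k\le\mathbf E\Big[\iota_k\min\Big(1,\frac{|\tilde r^k|+|b^k|+C\varepsilon}{\Sigma}\Big)\Big].$$

Up to $o(1)$ in total variation, $\iota_k$ is independent of $g$ and the earlier $\iota_j$, and its mean is at most $\Delta$. By (3.13) and the Cauchy–Schwarz inequality, the event $\mathcal N^c$ and the term with $\tilde r^k$ contribute at most
$$C\Delta\big(\delta_k+L_k\sqrt{\log(e/\delta_k)}\big).$$
By (3.2), (3.11) and (3.13), the remaining terms contribute at most $C\sqrt\Delta L_k\cdot\sqrt{\Delta\log(e/\delta_k)}$. Hence
$$\delta_{k+1}\le\delta_k+C\Delta\,\delta_k\log(e/\delta_k).$$
This gives $\log(e/\delta_{k+1})\ge(1-C\Delta)\log(e/\delta_k)$. For large $n$ we conclude that
$$\log(e/\delta_k)\ge e^{-2CT}\log(e/(4\varepsilon)).$$
So, by induction, all $\delta_k$ with $k\le K$ are as small as we wish when $\varepsilon$ is small, uniformly in $n$.

*Step 5. Verification of (E1)–(E4).* By (3.3), (3.10) and (3.11), both $\mathbf E|b^k|$ and $\mathbf E|h^k-\tilde h^k|$ are small. This gives (E1).

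By (3.8), $\omega^k$ corresponds to $Z'\sigma^k$, and $\zeta^0$ to $Z'\mathbf 1$, up to small errors. So (3.6) gives the first two bounds in (E2). The third follows from
$$1-\vartheta\le\langle\sigma^k,h^k\rangle=m_k^2+\nu_k^2-\alpha+\langle b^k,\sigma^k\rangle .$$
By (3.8) and (3.9), $\Pi s^k$ corresponds approximately to $Z'(v^k-\sigma^k)$. Its scalar product with $Z'\mathbf 1$ gives (E3).

For (E4), the projection $P_{E_j}\sigma^k$ is a linear function of $\sigma^0,\dots,\sigma^j$. Apply this function to $s^0,\dots,s^j$ and truncate the result to $[-1,1]$. We obtain a function of $\iota,\zeta^0,\dots,\zeta^{j-1}$ whose mean square distance from $s^k$ is at most $\operatorname{dist}(\sigma^k,E_j)^2+4\delta_k$. Now use (3.7) and (3.8).

Finally, replacing the empirical law of $\iota$ by the product law changes all these quantities by $o(1)$. $\square$

*Proof of Proposition 1.* Take $\vartheta,n,\eta,c_0$ as in Lemma 2. We may decrease $c_0$ so that $\|G\|\le C$ with probability at least $1-e^{-c_0N}$. By (3.1), it suffices to show that, with probability tending to one, the true dynamics is not $3\delta$-bad with $V\le\vartheta/4$. Note that $V$ and the $u_k$ are Lipschitz in the fields for the norms $\langle|h^k|,\mathbf 1\rangle$. We choose, in this order, a small $\eta_1$, a large $M$, a small $\eta_2$ and a small $\eta_3$.

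*Large overlaps.* Let $\mathcal S$ be the set of patterns $\mu$ with $|(A\sigma^k)_\mu|>M$ for some $k$. Then $|\mathcal S|\le sN$, where $s=C(n+1)/M^2$.

Approximate $A_{\mathcal S}\sigma^k$ by a point $w^k$ of an $\eta_1$-net of a ball, and put $\beta_k=\|w^k\|$. Define $b^k$ by truncating $A_{\mathcal S}^Tw^k$ at $\pm1/\eta_1$ and rounding towards zero to $\eta_1\mathbb Z$. Then $b^k$ approximates $A_{\mathcal S}^TA_{\mathcal S}\sigma^k$ in mean absolute value, and $\langle b^k,\sigma^k\rangle\ge\beta_k^2-\eta$.

Apply the norm bound for random matrices and a union bound. With probability tending to one, the following hold for all $\mathcal S$ with $|\mathcal S|\le sN$, where $s'=\sqrt{s\log(e/s)}$:

- $\|A_{\mathcal S}1_I\|\le Cs'$ for every class $I$;
- $\|A_{\mathcal S,B_k}\|\le C(\sqrt\Delta+s')$ for every $k$;
- $\|A_{\mathcal S,I}\|\le C(\sqrt{y\log(e/y)}+s')$ for every set $I$ of size $yN$.

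Thus $(b,\beta)$ is $\eta$-regular for large $M$. Also for large $M$, there are at most $e^{c_0N/10}$ choices of $\mathcal S$ and the net points. Fix one choice and condition on $A_{\mathcal S}$. This fixes $b$ and leaves the other rows independent.

*The remaining patterns.* Let $\mathcal C$ be the set of triples $(\sigma,y,x)$ with the following properties:

- $\sigma$ is admissible and $\langle b^k,\sigma^k\rangle\ge\beta_k^2-\eta$ for all $k$;
- $y^k\in(\eta_3\mathbb Z\cap[-M,M])^{\mathcal S^c}$, $x^k\in(\eta_3\mathbb Z)^N$ and $\|x^k\|\le C$;
- for the fields $m_k+b^k+x^k-\alpha\sigma^k$, the sequence $\sigma$ is $2\delta$-bad and has $V\le\vartheta/2$.

Then $\log|\mathcal C|=O(N)$. Put $\Psi(r)=\sqrt{1+r^2}-1$. For a matrix $\mathsf X$ with rows indexed by $\mathcal S^c$, define the penalty of a triple by
$$P(\mathsf X)=\sum_k\Big[\sum_\mu\Psi\big(y^k_\mu-(\mathsf X\sigma^k)_\mu\big)+\sum_i\Psi\big(x_i^k-(\mathsf X^Ty^k)_i\big)\Big].$$
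If the true dynamics is $3\delta$-bad with $V\le\vartheta/4$, rounding produces a triple in $\mathcal C$ with $P(A_{\mathcal S^c})\le\eta_2N/2$.

Suppose instead that a triple has $P(G)\le\eta_2N$ for a Gaussian matrix $G$ with $\|G\|\le C$. Delete the rows in which some $|y^k_\mu-(G\sigma^k)_\mu|$ exceeds $1$. There are at most $3\eta_2N$ of them. For the remaining matrix $G'$,
$$\langle|x^k-G'^TG'\sigma^k|,\mathbf 1\rangle\le CM\sqrt{\eta_2}.$$
So $\sigma$ violates the conclusion of Lemma 2 for $G'$. Summing over the sets of deleted rows, for small $\eta_2$ we get
$$\mathbf P\{\min_{\mathcal C}P(G)\le\eta_2N\}\le e^{-c_0N/2}.\tag{3.14}$$

We transfer this bound by Lindeberg's method [6]. Put $\lambda=c_0/(2\eta_2)$ and, for a large constant $\ell$,
$$\Phi(\mathsf X)=\ell^{-1}\log\sum_{\mathcal C}e^{-\ell\lambda P(\mathsf X)} .$$
The $j$-th derivative of $\Phi$ in one entry of $\sqrt N\mathsf X$ is $O(N^{-j/2})$ for $j\le3$. By Taylor's formula, replacing one random sign by a standard Gaussian multiplies $\mathbf Ee^\Phi$ by $1+O(N^{-3/2})$. Hence $\mathbf Ee^{\Phi(A_{\mathcal S^c})}\le e^{O(\sqrt N)}\mathbf Ee^{\Phi(G)}$.

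Markov's inequality and (3.14) now give
$$\mathbf P\{\min_{\mathcal C}P(A_{\mathcal S^c})\le\eta_2N/2\}\le e^{c_0N/4+O(\sqrt N)}\,|\mathcal C|^{1/\ell}\cdot2e^{-c_0N/2}\le e^{-c_0N/5}$$
for large $\ell$. Summing over $\mathcal S$ and the net points proves Proposition 1. $\square$
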